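\documentclass[letterpaper,10pt,conference]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cube}{\{\pm1\}^n}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\SOS}{\mathrm{SOS}}
\newcommand{\defeq}{\triangleq}
\newcommand{\norm}[2]{\lVert #1\rVert_{#2}}
\newcommand{\fro}[1]{\lVert #1\rVert_{\mathrm F}}
\newcommand{\CSLPD}{\textbf{CS-LPD}}
\newcommand{\CCLPD}{\textbf{CC-LPD}}
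\newcommand{\CCMLD}{\textbf{CC-MLD}}
\newcommand{\CCSDPD}{\textbf{CC-SDPD}}
\newcommand{\optprog}[3]{%
  \begin{center}\fbox{$\begin{array}{lll}
  \text{#1}: & \text{maximize} & #2\\
  & \text{subject to} & #3
  \end{array}$}\end{center}}

\title{Convex Decoding Needs Low-Density Parity Checks:\\
Nearly Exponential Lower Bounds for LP and SDP Decoders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dense random zero-one matrix defines a real code in which a small linear
program corrects a constant fraction of errors. We show that the binary code
defined by the same matrix cannot be decoded, at any constant noise level, by
any linear or semidefinite relaxation of size $\exp(o(n/\log^2 n))$. More
generally, a binary linear code that some relaxation of size $N\ge n$ decodes
on the binary symmetric channel must have $\Omega(n)$ independent parity
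checks of weight $O(\log N\,(\log\log N)^2)$. This weight is optimal up to the
factor $(\log\log N)^2$. The proof approximates noisy positive semidefinite
functions by low-degree squares with nearly exponentially small error. It also
gives a lower bound of $\exp(\Omega(n/\log^2n))$ on the size of semidefinite
relaxations that approximate Max-3XOR or Max-3SAT better than a random
assignment.
\end{abstract}

\section{Introduction}

Cand\`es and Tao~\cite{CT} showed that errors in a real-valued code can be
corrected by $\ell_1$ minimization, which we call \CSLPD. Feldman, Wainwright,
and Karger~\cite{FWK} introduced a linear programming (LP) decoder for binary
codes, which we call \CCLPD. Dimakis and Vontobel~\cite{DV} connected the two:
a zero-one matrix that performs well under \CCLPD\ also performs well under
\CSLPD. They asked about the opposite direction; see also~\cite{DSV}.

The two decoders are known to work on rather different matrices. Almost every
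dense matrix is good for \CSLPD. The guarantees for \CCLPD\ and its variants at
constant noise~\cite{FMSSW,ADS,FS} concern codes defined by short local
constraints. For the particular relaxation of~\cite{FWK} this restriction is
well understood, since long parity checks give weak
inequalities~\cite{VK,ZSF}. Other limitations are known for that relaxation
with all redundant checks added~\cite{Kashyap,BA}. Closest to our subject,
Ghazi and Lee~\cite{GL} proved lower bounds for the Sherali--Adams and Lasserre
hierarchies on random low-density parity-check (LDPC) codes.

Each of these results concerns a prescribed way of writing down the
relaxation. They leave open whether some other LP or semidefinite program
(SDP), designed for the code at hand with arbitrary auxiliary variables and
unlimited preprocessing, could do for dense binary codes what \CSLPD\ does for
dense real codes. We show that none can. The results are as follows.

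\begin{itemize}
\item If any LP or SDP relaxation of size $N\ge n$ decodes a binary linear code
of length $n$ on a fixed binary symmetric channel (BSC), then the code has
$\Omega(n)$ independent parity checks of weight
$O(\log N\,(\log\log N)^2)$ (Theorem~\ref{thm:bsc}).

\item A code with dual distance $\Delta$ requires size
$\exp(\Omega(\Delta/\log^2\Delta))$, on the BSC and on the binary-input
additive white Gaussian noise channel (AWGNC)
(Corollary~\ref{cor:channels}). The exponent is optimal up to the factor
$\log^2\Delta$. For Reed--Muller codes of constant rate the bound is
$\exp(n^{1/2-o(1)})$.

\item There are zero-one matrices that are order-optimal for \CSLPD\ and define
asymptotically good binary codes, but for which every LP or SDP decoder has
size $\exp(\Omega(n/\log^2n))$ (Corollary~\ref{cor:matrices}). Thus no choice
of relaxation yields a converse to~\cite{DV}.

\item The lower bound $\exp(\Omega(n/\log^2 n))$ also holds for SDP
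descriptions of explicit zero-one polytopes in $\R^n$ and of the cut polytope,
and for nontrivial SDP approximations of Max-3XOR and Max-3SAT
(Corollary~\ref{cor:csp}).
\end{itemize}

The last item can be compared with the literature on extended formulations.
The best SDP bounds known to us for the cut polytope and for these
approximation problems are those of Lee, Raghavendra, and Steurer~\cite{LRS}.
They are, respectively, $\exp(n^{\gamma})$ with $\gamma<1/5$, and
quasi-polynomial. For LPs, Kothari, Meka, and Raghavendra~\cite{KMR} obtained
$\exp(n^{\Omega(1)})$ for the approximation problems, Brown-Cohen and
Raghavendra~\cite{BR} treated random instances, and G\"o\"os, Jain, and
Watson~\cite{GJW} obtained $\exp(\Omega(n/\log n))$ for an explicit zero-one
polytope in $\R^n$.

We follow the overall plan of~\cite{LRS}, which is to factor a slack matrix and
replace a factor by a low-degree square. Our test functional is a truncated
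likelihood ratio, as in pseudo-calibration~\cite{BHKKMP,BR}. The new ingredient
is Theorem~\ref{thm:squares}. It says that, after a little noise, degree $q$
suffices for an error of $\exp(-\Omega(q/\log^2q))$, whatever the number of
variables.

Our results apply to decoders whose feasible set depends only on the code, with
the received word entering through the linear cost function. They say nothing
about iterative decoders, or about programs whose constraints are computed from
the received word.

Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:setup} defines
the decoders. Section~\ref{sec:squares} proves the approximation theorem.
Section~\ref{sec:bridge} uses it to show that a small relaxation of a code
without short checks behaves like the whole cube.
Section~\ref{sec:translation} derives the lower bounds, and
Section~\ref{sec:conclusions} lists open problems.

\section{Basic Notation}
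\label{sec:notation}

We identify $\Ftwo$ with $\{\pm1\}$ through $b\mapsto(-1)^b$. A parity check of
a linear code is a word of its dual code. The dual distance is the least weight
of a non-zero parity check. For $U\subseteq\{1,\dots,n\}$ let
$\chi_U(x)\defeq\prod_{i\in U}x_i$. A distribution on $\cube$ is
\emph{$w$-wise uniform} if $\E\chi_U=0$ whenever $1\le|U|\le w$. The uniform
distribution on a linear code has this property exactly when the dual distance
exceeds $w$.

We write $X\succeq0$ if the real symmetric matrix $X$ is positive semidefinite
(PSD), and $\fro{X}$ for the Frobenius norm. For $r\times r$ matrices
$0\preceq X\preceq Y$ we have $\fro X\le\fro Y$ and
$\fro X\le\tr X\le\sqrt r\,\fro X$. For a real rectangular matrix $S$ we put
$|S|^2\defeq S^{\mathsf T}S$.

A matrix-valued function on $\cube$ has a unique expansion
$F=\sum_U\hat F(U)\chi_U$. Its degree is the largest $|U|$ with
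$\hat F(U)\neq0$. We call $F$ PSD if all its values are PSD. With $x$ uniform
on $\cube$, we set
\[
 \langle F,G\rangle\defeq\E\tr F(x)^{\mathsf T}G(x),\quad
 \norm Fp\defeq\big(\E\fro{F(x)}^p\big)^{1/p}.
\]
For $a\ge0$, the noise operator and the derivatives are
\begin{align*}
 T_aF&\defeq\sum_Ue^{-a|U|}\hat F(U)\chi_U,\\
 \partial_UF&\defeq\sum_{V\supseteq U}\hat F(V)\chi_{V\setminus U}.
\end{align*}
Equivalently, $T_aF(x)=\E F(y)$, where the \emph{noisy copy} $y\in\cube$ has
independent coordinates with means $e^{-a}x_i$. Hence $T_a$ preserves the order
$\preceq$ and does not increase any of the norms $\norm\cdot p$.

Finally, we use the increasing function
\[
 g(s)\defeq\frac{s}{\ln^2(s+8)}\qquad(s\ge0),
\]
which satisfies $g(\alpha s)\ge\alpha g(s)$ for $0\le\alpha\le1$. The letter
$c$ denotes a positive absolute constant that may change between statements.

\section{Decoding by Convex Relaxations}
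\label{sec:setup}

\subsection{The Setup}

A uniformly random codeword of a linear code $\cC\subseteq\cube$ is sent over a
memoryless channel. Let $\lambda\in\R^n$ be the vector of log-likelihood
ratios. On the BSC with crossover probability $p<1/2$, it is a positive
multiple of the received word $y\in\cube$. Maximum-likelihood decoding is the
problem
\optprog{\CCMLD}{\langle\lambda,x'\rangle}{x'\in\cC.}

\begin{definition}
A set $\cP$ has an \emph{SDP description of size $N$} if it is the image, under
an affine map, of the set of $N\times N$ PSD matrices in some affine space. If
also $\cC\subseteq\cP$, then $\cP$ is a \emph{relaxation of $\cC$ of size $N$}.
\end{definition}

Every relaxation gives a decoder:
\optprog{\CCSDPD}{\langle\lambda,x'\rangle}{x'\in\cP.}
We say that it \emph{succeeds} if the transmitted codeword is a maximizer, so
ties count in its favor.

Taking diagonal matrices, we see that a polytope described by $N$ inequalities,
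with any number of auxiliary variables and equations, has an SDP description of
size $N$. In particular, \CCLPD\ is a special case, of size polynomial in the
dimensions of the parity-check matrix~\cite{FWK}. So are trellis decoding and
the decoders of~\cite{FS,GL}, with their respective sizes. We place no
restriction on the coefficients of the description or on the time needed to
find it.

\subsection{Factorizations}

The next lemma combines the PSD version~\cite{GPT,FMPTW} of Yannakakis'
factorization theorem~\cite{Yan} with a rescaling of the kind introduced
in~\cite{BDP}.

\begin{lemma}
\label{lem:factor}
Let $\cP$ have an SDP description of size $N$, and let $\cX\subseteq\cP$ be
finite and non-empty. Let $(\ell_y)_{y\in\cY}$ be finitely many affine functions
that are non-negative on $\cP$ and at most $M$ on $\cX$. Then there are PSD
matrices $A(y)$ and $B(x)$ of some order $r\le N+1$ such that, for $x\in\cX$
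and $y\in\cY$,
\[
 \ell_y(x)=\tr A(y)B(x),\quad \tr A(y)\le r,\quad \tr B(x)\le M.
\]
\end{lemma}

\begin{IEEEproof}
Choose a feasible matrix $Z_x$ that maps to $x$, for each $x\in\cX$. Restrict
the SDP to the sum of the ranges of the $Z_x$. Their average is now positive
definite, so strong duality holds and the dual optimum is attained. This gives
$\ell_y(x)=\tr(A_yZ_x)+\alpha_y$ with $A_y\succeq0$ and $\alpha_y\ge0$. Put
$A(y)=A_y\oplus\alpha_y$ and $B(x)=Z_x\oplus1$.

If all $A(y)$ vanish, take $B=0$. Otherwise, compress all matrices to the sum
of the ranges of the $A(y)$, and let $r$ be its dimension. Let $\bar A$
maximize the determinant on $\conv\{A(y)\}$. It is positive definite. Replacing
$A$ by $\bar A^{-1/2}A\bar A^{-1/2}$ and $B$ by $\bar A^{1/2}B\bar A^{1/2}$, we
may assume that $\bar A$ is the identity. The derivative of $\ln\det$ at the
identity, toward $A(y)$, is $\tr A(y)-r$, and it must be non-positive. Finally,
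$\tr B(x)=\tr\bar AB(x)$ is a convex combination of the numbers $\ell_y(x)$.
\end{IEEEproof}

\section{Noise and Low-Degree Squares}
\label{sec:squares}

Fix $r$. Let $\SOS_q$ be the set of functions $|\Phi|^2$, where $\Phi$ has
degree at most $q$, has $r$ columns, and has any finite number of rows.
Stacking matrices shows that $\SOS_q$ is a convex cone. The goal of this
section is the following theorem.

\begin{theorem}
\label{thm:squares}
Let $F$ be a PSD function on $\cube$ with values of order $r$. For every
$0<\tau\le1$ and every integer $q\ge0$ there is $P\in\SOS_q$ with
$\norm{T_\tau F-P}2\le\varepsilon\,\norm F2$, where
\begin{equation}
 \varepsilon\defeq20\sqrt r\,\exp\big(-c\,g(\tau^{3/2}q)\big).
 \label{eq:eps}
\end{equation}
\end{theorem}

The idea is to spend the noise in small portions. One portion splits a PSD
function into a smoothed square and a PSD remainder whose norm is smaller by a
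constant factor. We then repeat the operation on the remainder. Meanwhile,
further noise separates the high-degree parts from the squares already
obtained. These parts are PSD too, so they can be treated as new remainders.

\subsection{Expanding a Noisy Square}

For a function $S$ with $r$ columns, define the PSD functions
\[
 Q_j(a)\defeq(1-e^{-2a})^j\sum_{|U|=j}|T_a\partial_US|^2
 \qquad(j\ge0,\ a>0).
\]

\begin{lemma}
\label{lem:expand}
We have $T_a|S|^2=\sum_jQ_j(a)$. In particular, $T_a$ maps $\SOS_q$ into
itself. Moreover, if $1-e^{-2a'}=2(1-e^{-2a})$, then
\begin{equation}
 T_{a'-a}Q_j(a)=\sum_{l\ge j}\binom lj2^{-l}Q_l(a').
 \label{eq:thin}
\end{equation}
\end{lemma}

\begin{IEEEproof}
Let $y$ be a noisy copy of $x$. Expanding the multilinear polynomial $S$ around
$e^{-a}x$ gives
\[
 S(y)=\sum_U(T_a\partial_US)(x)\prod_{i\in U}(y_i-e^{-a}x_i).
\]
The factors $y_i-e^{-a}x_i$ are independent, with mean zero and variance
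$v\defeq1-e^{-2a}$. The first identity follows by orthogonality.

Now apply that identity, with time $a'-a$, to $T_a\partial_US$. We have
$\partial_VT_a=e^{-a|V|}T_a\partial_V$ and
$(1-e^{-2(a'-a)})e^{-2a}=v$. Also, $\partial_V\partial_U$ equals
$\partial_{U\cup V}$ for disjoint $U,V$ and vanishes otherwise. Hence
\[
 T_{a'-a}\big(v^{|U|}|T_a\partial_US|^2\big)
 =\sum_{W\supseteq U}v^{|W|}|T_{a'}\partial_WS|^2.
\]
Summing over $|U|=j$ proves~\eqref{eq:thin}.
\end{IEEEproof}

\subsection{Removing One Square}

\begin{lemma}
\label{lem:remove}
Let $F$ be PSD, and let $S$ be its pointwise PSD square root. For every $a>0$,
the function $R\defeq T_aF-|T_aS|^2$ is PSD and satisfies
$\norm R2\le2^{-1/2}\norm F2$.
\end{lemma}

\begin{IEEEproof}
Let $X,Y\succeq0$. Since $X-Y\preceq X$, each positive eigenvalue of $X-Y$ is at
most the corresponding eigenvalue of $X$. The same holds for $Y-X$ and $Y$.
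Therefore
\begin{equation}
 \tr(X-Y)^4\le\tr X^4+\tr Y^4.
 \label{eq:fourth}
\end{equation}
If $y,y'$ are independent noisy copies of $x$, then
$R(x)=\frac12\E\big[(S(y)-S(y'))^2\mid x\big]\succeq0$. Thus
\[
 \norm R2^2
 \overset{\text{(a)}}\le\tfrac14\E\tr\big(S(y)-S(y')\big)^4
 \overset{\text{(b)}}\le\tfrac12\norm F2^2,
\]
where step~(a) is Jensen's inequality, and step~(b) uses~\eqref{eq:fourth} and
the fact that $y$ and $y'$ are each uniform when $x$ is.
\end{IEEEproof}

\subsection{Truncating a Smoothed Function}

To approximate a square in $\norm\cdot2$, we approximate its root in
$\norm\cdot4$. We do so with complex noise parameters~\cite{Weissler} and a
conformal map, a method used for related inequalities by Eskenazis and
Ivanisvili~\cite{EI}.

\begin{lemma}
\label{lem:truncate}
For every real matrix-valued $\Psi$, every $b>0$, and every integer $q\ge0$,
there is a real $\Phi$ of degree at most $q$ with
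\[
 \norm{T_b\Psi-\Phi}4\le\exp\big(-q\tanh^{3/2}(b/2)\big)\norm\Psi4.
\]
\end{lemma}

\begin{IEEEproof}
For complex $z$ let $\Psi_z\defeq\sum_Uz^{|U|}\hat\Psi(U)\chi_U$. We first show
that
\begin{equation}
 |1-z^2|\le2(1-|z|^2)\ \ \Rightarrow\ \ \norm{\Psi_z}4\le\norm\Psi4.
 \label{eq:lens}
\end{equation}
We can apply the multiplier one coordinate at a time. It therefore suffices to
consider $\alpha+\beta x$, where $x=\pm1$ and $\alpha,\beta$ lie in a complex
Hilbert space. With $\gamma=\langle\alpha,\beta\rangle$, linear in $\beta$,
\[
 \E\lVert\alpha+z\beta x\rVert^4
 =\big(\lVert\alpha\rVert^2+|z|^2\lVert\beta\rVert^2\big)^2+4(\re z\gamma)^2.
\]
When the parameter changes from $1$ to $z$, the first term decreases by at
least $2(1-|z|^2)|\gamma|^2$. The second term increases by
\[
 2\re\big((z^2-1)\gamma^2\big)-2(1-|z|^2)|\gamma|^2
 \le2(1-|z|^2)|\gamma|^2.
\]
This proves~\eqref{eq:lens}.

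Let $\phi(\zeta)\defeq\tanh\big(\frac23\operatorname{artanh}\zeta\big)$. This
function is analytic in the unit disc and extends continuously to its closure.
It has real Taylor coefficients, and $\phi(0)=0$. For $z=\tanh\theta$ we have
$1-|z|^2=|1-z^2|\cos(2\im\theta)$. Since
$|\im\frac23\operatorname{artanh}\zeta|\le\pi/6$, all values of $\phi$ satisfy
the hypothesis of~\eqref{eq:lens}.

Write $\Psi_{\phi(\zeta)}=\sum_{j\ge0}\zeta^jC_j$. Because $\phi(0)=0$, the real
function $C_j$ has degree at most $j$. Choose $\omega\in(0,1)$ with
$\phi(\omega)=e^{-b}$, that is,
\[
 \frac{1-\omega}{1+\omega}=\tanh^{3/2}(b/2).
\]
Let $K(\theta)=\sum_{j\in\mathbb Z}\omega^{|j|}e^{\mathrm ij\theta}$ be the
Poisson kernel, which is non-negative and has mean one. Define
\begin{align*}
 D&\defeq\omega^{q+1}\int_0^{2\pi}\Psi_{\phi(e^{\mathrm i\theta})}\,
      e^{-\mathrm i(q+1)\theta}K(\theta)\,\frac{\mathrm d\theta}{2\pi}\\
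  &=\sum_{j\ge0}\omega^{q+1+|j-q-1|}C_j.
\end{align*}
The terms with $j>q$ agree with those of $T_b\Psi=\sum_j\omega^jC_j$. Hence
$\Phi\defeq T_b\Psi-D$ has degree at most $q$. By~\eqref{eq:lens},
$\norm D4\le\omega^{q+1}\norm\Psi4$. The claim follows from
$1-\omega\ge\tanh^{3/2}(b/2)$.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:squares}}

Let $\dist(G)\defeq\inf_{P\in\SOS_q}\norm{G-P}2$. This functional is
subadditive and positively homogeneous. By Lemma~\ref{lem:expand}, it does not
increase under $T_a$. For $t\ge0$ define
\[
 u(t)\defeq\sup\big\{\dist(T_tF)\bigm|F\text{ PSD},\ \norm F2\le1\big\},
\]
so that $u(t)\le1$. We derive a recursion for $u$.

\emph{Parameters.} Put $s\defeq\tau^{3/2}q/71$. If $s<8$, then $P=0$ works when
$c$ is small enough. Otherwise, let $k_i\defeq4i^22^i$, and let $I\ge1$ be the
largest integer with $k_I\le s$. Put $v\defeq\tau/2$, and define
$a_0<\dots<a_I$ by
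\[
 1-e^{-2a_i}=2^{i-I}v.
\]
Since $v\le1/2$, we have
\begin{equation}
 a_i\le2^{i-I}v,\qquad b\defeq a_I-a_{I-1}\ge v/4.
 \label{eq:times}
\end{equation}

\emph{Decomposition.} Let $F$ be PSD with $\norm F2\le1$, and form the
functions $Q_j(a)$ from $S=F^{1/2}$. Let $h_0(0)=1$, and $h_0(j)=0$ for $j>0$.
For $1\le i\le I$ define
\[
 \tilde h_i(l)\defeq\sum_{j\le l}\binom lj2^{-l}h_{i-1}(j),
\]
and let $h_i(l)$ equal $\tilde h_i(l)$ for $l\le k_i$ and zero for $l>k_i$. All
these numbers lie in $[0,1]$. Set
\begin{align*}
 G_i&\defeq\sum_lh_i(l)Q_l(a_i)&&(0\le i\le I),\\
 R_i&\defeq\sum_{l>k_i}\tilde h_i(l)Q_l(a_i)&&(1\le i\le I),
\end{align*}
and $R_0\defeq T_{a_0}F-G_0$. By~\eqref{eq:thin},
$T_{a_i-a_{i-1}}G_{i-1}=G_i+R_i$. Therefore, for every $t\ge v$,
\begin{equation}
 T_tF=T_{t-a_I}G_I+\sum_{i=0}^IT_{t-a_i}R_i.
 \label{eq:decomposition}
\end{equation}

\emph{The remainders.} Since $G_0=|T_{a_0}S|^2$, Lemma~\ref{lem:remove} shows
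that $R_0$ is PSD with $\norm{R_0}2\le\theta_0\defeq2^{-1/2}$. For $i\ge1$ and
$l>k_i$,
\begin{align*}
 \tilde h_i(l)
 &\overset{\text{(a)}}\le\Pr\big[\mathrm{Bin}(k_i,\tfrac12)\le k_{i-1}\big]\\
 &\overset{\text{(b)}}\le\exp\big(-2(k_i/2-k_{i-1})^2/k_i\big)\\
 &\overset{\text{(c)}}\le\exp(-2^{i+1})\defeq\theta_i.
\end{align*}
Here step~(a) holds because $h_{i-1}$ vanishes above $k_{i-1}$, step~(b) is
Hoeffding's inequality, and step~(c) uses $k_i/2-k_{i-1}=2^{i+1}(2i-1)$. By
Lemma~\ref{lem:expand}, $0\preceq R_i\preceq\theta_iT_{a_i}F$. Hence
$\norm{R_i}2\le\theta_i$.

\emph{The last square.} Let $\Psi$ be obtained by stacking the matrices
\[
 \sqrt{h_I(|U|)\,v^{|U|}}\;T_{a_{I-1}}\partial_US\qquad(|U|\le k_I).
\]
Then $G_I=|T_b\Psi|^2$, and
\[
 |\Psi|^2=\sum_lh_I(l)\,2^lQ_l(a_{I-1})\preceq2^sT_{a_{I-1}}F.
\]
Taking traces gives $\norm\Psi4^2\le2^s\sqrt r$. By~\eqref{eq:times},
$\tanh(b/2)\ge\tanh(\tau/16)\ge\tau/17$, so $q\tanh^{3/2}(b/2)\ge s$.
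Lemma~\ref{lem:truncate} provides $\Phi$ of degree at most $q$ with
$\norm{T_b\Psi-\Phi}4\le e^{-s}\norm\Psi4$. By the Cauchy--Schwarz inequality,
\begin{align*}
 \dist(G_I)&\le\norm{T_b\Psi-\Phi}4\big(\norm{T_b\Psi}4+\norm\Phi4\big)\\
 &\le3\sqrt r\,(2/e)^s\defeq\eta.
\end{align*}

\emph{The recursion.} All $R_i$ are PSD, so~\eqref{eq:decomposition} yields
\begin{equation}
 u(t)\le\eta+\sum_{i=0}^I\theta_i\,u(t-a_i)\qquad(t\ge v).
 \label{eq:recursion}
\end{equation}
Let $L\defeq2^I/(8v)$. By~\eqref{eq:times}, $La_i\le2^i/8$, and so
\[
 \sum_{i=0}^I\theta_ie^{La_i}
 \le\frac{e^{1/8}}{\sqrt2}+\sum_{i\ge1}e^{-\frac{15}8 2^i}
 <0.802+0.025<\frac56.
\]
We claim that $u(t)\le e^{-L(t-v)}+6\eta$ for all $t\ge0$. For $t\le v$ this
follows from $u\le1$. If $t>v$ and the claim holds on $[0,t-a_0]$,
then~\eqref{eq:recursion} gives
$u(t)\le\eta+\frac56e^{-L(t-v)}+5\eta$. Induction in steps of length $a_0$
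proves the claim.

Take $t=\tau=2v$. Since $2^I\le s/4$,
\[
 u(\tau)\le e^{-2^I/8}+18\sqrt r\,(2/e)^s\le19\sqrt r\,e^{-2^I/8}.
\]
Finally, $s<k_{I+1}=8(I+1)^22^I$ and $I+1\le\log_2s$. Hence
$2^I>s/(8\log_2^2s)$, which is at least a constant times $g(\tau^{3/2}q)$. This
proves the theorem.\hfill$\blacksquare$

\section{A Bridge Between Codes and the Full Cube}
\label{sec:bridge}

Theorem~\ref{thm:squares} concerns the uniform distribution on the cube, of
which a code occupies an exponentially small part. Low-degree polynomials let
us pass between the two.

Let $\mu$ be $4q$-wise uniform. The characters $\chi_U$ with $|U|\le2q$ are then
orthonormal under $\mu$. For a matrix-valued function $B$ on the support of
$\mu$, define a function on the whole cube by
\[
 B^\mu\defeq\sum_{|U|\le2q}\E_\mu[B\chi_U]\,\chi_U.
\]
Bessel's inequality gives
\begin{equation}
 \norm{B^\mu}2^2\le\E_\mu\fro B^2.
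 \label{eq:bessel}
\end{equation}
The function $B^\mu$ need not be PSD when $B$ is, but noise almost restores this
property. We write $X=X_+-X_-$ for the decomposition of a symmetric matrix into
its positive and negative parts.

\begin{lemma}
\label{lem:negative}
Let $B$ be PSD of order $r$, let $0<\tau\le1$, and let $\varepsilon$ be as
in~\eqref{eq:eps}. Then
\[
 \norm{(T_\tau B^\mu)_-}2\le\varepsilon\,\norm{B^\mu}2.
\]
\end{lemma}

\begin{IEEEproof}
Apply Theorem~\ref{thm:squares} to $F\defeq(T_\tau B^\mu)_-$. The resulting $P$
is PSD and has degree at most $2q$. Thus
$\langle B^\mu,P\rangle=\E_\mu\tr BP\ge0$, and
\begin{align*}
 \norm F2^2&=-\langle T_\tau B^\mu,F\rangle=-\langle B^\mu,T_\tau F\rangle\\
 &\le\langle B^\mu,P-T_\tau F\rangle
 \le\varepsilon\,\norm{B^\mu}2\norm F2.
\end{align*}
\end{IEEEproof}

We apply this lemma twice, once to the codewords and once to the received
words.

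\begin{theorem}
\label{thm:bridge}
Let $\mu$ and $\nu$ be $w$-wise uniform distributions on $\cube$. Let $\cP$
contain the support of $\mu$ and have an SDP description of size $N$. Let
$\beta_1,\dots,\beta_n\ge0$ sum to one, let $0<\delta\le1$, and put
\[
 \cY\defeq\Big\{y\in\cube\Bigm|
 \sup_{x'\in\cP}\sum_i\beta_iy_ix'_i\le1-\delta\Big\}.
\]
Then
\[
 \nu(\cY)\le\frac{160}\delta\,(N+1)^{3/2}\exp\big(-c\,g(\delta^{3/2}w)\big).
\]
\end{theorem}

\begin{IEEEproof}
We may assume that $w\ge4$ and that $\cY$ is non-empty, as the claim is
otherwise trivial for small $c$. Put $q\defeq\lfloor w/4\rfloor\ge w/8$ and
$\tau\defeq\delta/4$. Apply Lemma~\ref{lem:factor}, with $M=2$, to the support
of $\mu$ and the functions
\[
 \ell_y(x)\defeq1-\delta-\sum_i\beta_iy_ix_i\qquad(y\in\cY).
\]
Set $A(y)=0$ for $y\notin\cY$. By~\eqref{eq:bessel}, $\norm{A^\nu}2\le r$ and
$\norm{B^\mu}2\le2$. We estimate
$\Gamma\defeq\langle T_\tau A^\nu,T_\tau B^\mu\rangle$ in two ways.

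First, split both functions into positive and negative parts. The inner product
of two PSD functions is non-negative, so only the two cross terms can make a
negative contribution. By Lemma~\ref{lem:negative},
\[
 \Gamma\ge-2\varepsilon\,\norm{A^\nu}2\norm{B^\mu}2\ge-4\varepsilon r.
\]

Second, with independent $x\sim\mu$ and $y\sim\nu$,
\begin{align*}
 \Gamma&=\sum_{|U|\le2q}e^{-2\tau|U|}\,
   \E\big[\mathbf 1_{\cY}(y)\,\ell_y(x)\chi_U(x)\chi_U(y)\big]\\
 &\overset{\text{(a)}}=\nu(\cY)\,(1-\delta-e^{-2\tau})
 \overset{\text{(b)}}\le-\frac\delta2\,\nu(\cY).
\end{align*}
For step~(a), note that $\E_\mu[\ell_y\chi_U]$ equals $1-\delta$ for
$U=\emptyset$, equals $-\beta_iy_i$ for $U=\{i\}$, and vanishes for
$2\le|U|\le2q$. Step~(b) uses $e^{-2\tau}\ge1-\delta/2$.

Hence $\nu(\cY)\le8\varepsilon r/\delta$. Substituting~\eqref{eq:eps} and
$r\le N+1$ completes the proof.
\end{IEEEproof}

\section{Translation into Lower Bounds}
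\label{sec:translation}

\subsection{The Role of Short Parity Checks for the BSC}

\begin{theorem}
\label{thm:bsc}
Let $\cC$ be a binary linear code of length $n$, used on the BSC with crossover
probability $0<p<1/2$. Suppose that its parity checks of weight at most $w$ span
a space of dimension at most $pn/2$. Then, for every relaxation of size $N$,
the success probability of \CCSDPD\ is at most
\[
 e^{-pn/32}+\frac{320}p(N+2n+1)^{3/2}\exp\big(-c\,g(p^{3/2}w)\big).
\]
\end{theorem}

\begin{IEEEproof}
Let $d\le pn/2$ be the dimension of the span of these checks. Choose $d$
coordinates onto which this span projects injectively, and let $\cI$ be the set
of the remaining coordinates. A check of weight at most $w$ that is supported in
$\cI$ vanishes on the chosen coordinates, and so it is zero. Thus the
restriction $x_\cI$ of the transmitted codeword $x$ is $w$-wise uniform. The
same holds for $y_\cI$, because the noise is independent of $x$.

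The set $\cP\cap[-1,1]^n$ has an SDP description of size $N+2n$, and so does its
projection $\cP'$ to the coordinates in $\cI$. By the Chernoff bound, at least
$3pn/4$ bits are flipped, except with probability $e^{-pn/32}$. Suppose that
this happens and that the decoder succeeds. Then every
$x'\in\cP\cap[-1,1]^n$ satisfies
\begin{align*}
 \sum_{i\in\cI}y_ix'_i&\le\langle y,x\rangle+d\le n-\tfrac32pn+d\\
 &=|\cI|+2d-\tfrac32pn\le(1-p/2)\,|\cI|.
\end{align*}
Theorem~\ref{thm:bridge}, applied to $\cP'$ with equal weights $\beta_i$ and
$\delta=p/2$, bounds the probability of this event.
\end{IEEEproof}

Fix $p$, and suppose that a relaxation of size $N\ge n$ succeeds with
probability at least $1/2$. For large $n$, the theorem forces more than $pn/2$
independent checks of weight $O(\log N\,(\log\log N)^2)$. In particular, a code
with a polynomial-size decoder is a subcode of an LDPC code with linear
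redundancy and check weight $O(\log n\,(\log\log n)^2)$.

\subsection{Dual Distance and Channels Beyond the BSC}

For a binary-input output-symmetric memoryless channel we can write
$\lambda_i=x_iZ_i$. Here the $Z_i$ are independent copies of a random variable
$Z$, and they are independent of $x$.

\begin{corollary}
\label{cor:channels}
Fix such a channel with $\E|Z|<\infty$ and $\Pr[Z<0]>0$, for example a BSC or an
AWGNC. There is $\gamma>0$ with the following property. Along any sequence of
linear codes with finite dual distance $\Delta\to\infty$ and relaxations of size
at most $\exp(\gamma\Delta/\ln^2\Delta)$, the success probability of \CCSDPD\
tends to zero.
\end{corollary}

\begin{IEEEproof}
Choose $0<\delta\le1$ with $\E Z<(1-\delta)\E|Z|$. Since $n\ge\Delta\to\infty$,
the law of large numbers gives $\sum_iZ_i<(1-\delta)\sum_i|Z_i|$ with
probability tending to one. Condition on such values of the $Z_i$. Put
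$\beta_i=|Z_i|/\sum_j|Z_j|$ and $y_i=x_i\operatorname{sign}Z_i$, where
$\operatorname{sign}0=1$. Both $x$ and $y$ are $(\Delta-1)$-wise uniform, and
success implies $y\in\cY$ in Theorem~\ref{thm:bridge}.
\end{IEEEproof}

For example, a Reed--Muller code of length $n=2^m$ and rate bounded away from
zero has order $j\ge m/2-O(\sqrt m)$. Its dual distance is
$2^{j+1}\ge n^{1/2-o(1)}$. These codes achieve capacity under
\CCMLD~\cite{AS}, but \CCSDPD\ needs size $\exp(n^{1/2-o(1)})$ at every fixed
noise level.

\emph{Remark:} The exponent is optimal up to the factor $\ln^2\Delta$. Fix a
positive rate below capacity. A typical random linear code of that rate and of
length $m$ has dual distance $\Omega(m)$ and error probability $e^{-\Omega(m)}$
under \CCMLD. Take the direct sum of $n/m$ copies, where $m$ is at least a large
constant times $\log n$. Its dual distance is still $\Omega(m)$, and its error
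probability tends to zero. Its convex hull is the image of a product of
simplices, so it has an LP description of size at most $n2^m=\exp(O(m))$. This
example also shows that the weight in Theorem~\ref{thm:bsc} cannot be reduced
below order $\log N$.

\emph{Remark:} Rounding the coordinates of a fractional solution does not help.
On the BSC, let $\cP\subseteq[-1,1]^n$ have size
$\exp(o(\Delta/\log^2\Delta))$. By Theorem~\ref{thm:bridge}, with probability
tending to one every maximizer $\hat x$ satisfies
$\sum_i|\hat x_i-y_i|=n-\langle y,\hat x\rangle=o(n)$. The decoder essentially
returns the received word.

\subsection{Measurement Matrices as Parity-Check Matrices}

\begin{corollary}
\label{cor:matrices}
Let $H\in\{0,1\}^{\lfloor n/2\rfloor\times n}$ have an all-one first row and
independent uniform entries elsewhere. There is $\gamma>0$ such that, with
probability tending to one, the following hold.
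\begin{enumerate}
\item \CSLPD\ with measurement matrix $H$ recovers every real vector with at
most $\gamma n$ non-zero entries.
\item The binary code with parity-check matrix $H$ has rate at least $1/2$ and
minimum distance at least $\gamma n$.
\item On any fixed BSC or AWGNC, a relaxation of this code that succeeds with
probability at least $1/2$ has size $\exp(\Omega(n/\log^2n))$.
\end{enumerate}
\end{corollary}

\begin{IEEEproof}
Subtracting the first row from twice each other row gives a matrix of
independent signs. The real nullspace of this matrix contains that of $H$. It
has the restricted isometry property of linear order with probability tending to
one~\cite{BDDW}, so the first claim follows from~\cite{CT}.

A fixed non-zero binary word is a codeword with probability at most
$2^{1-\lfloor n/2\rfloor}$. A binary sum of rows that involves a random row is
uniform on $\Ftwo^n$. For small $\gamma$ there are at most $2^{n/4}$ words of
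weight below $\gamma n$. Two union bounds now show that the distance and the
dual distance are at least $\gamma n$. The last claim follows from
Corollary~\ref{cor:channels}.
\end{IEEEproof}

\subsection{Consequences Beyond Decoding}

An instance of a constraint satisfaction problem of arity $k$ is an average
$f:\cube\to[0,1]$ of zero-one functions, each depending on at most $k$
variables. Negating variables gives the instances $f_y(x)\defeq f(xy)$, where
$xy$ is the coordinate-wise product. As in~\cite{LRS}, an SDP relaxation of size
$N$ consists of a set $\cP$ with an SDP description of that size, points
$v_x\in\cP$ for $x\in\cube$, and for each instance $f$ an affine function that
equals $f(x)$ at every $v_x$. Its \emph{value} on $f$ is the supremum of this
function over $\cP$.

\begin{theorem}
\label{thm:csp}
Fix $k$ and $0<\delta\le1$. Suppose that an SDP relaxation of size $N\ge16$ has
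value at most $\alpha\le1$ on every $f_y$, $y\in\cube$. Then, on $\cube$, the
function $\alpha+\delta-f$ is a sum of squares of polynomials of degree
$O(\log N\,(\log\log N)^2)$. The implied constant depends only on $k$ and
$\delta$.
\end{theorem}

\begin{IEEEproof}
Lemma~\ref{lem:factor} gives $\alpha-f(xy)=\tr A(y)B(x)$, with $\norm A2\le r$
and $\norm B2\le1$. Substitute $y=xz$, average over $x$, and apply noise in $z$.
This gives
\[
 \alpha-T_\tau f(z)=\E_x\tr\big[(T_\tau A)(xz)B(x)\big].
\]
For a scalar function $h$ write $\norm h*\defeq\sum_U|\hat h(U)|$. We have
$\norm f*\le2^{k/2}$, so the choice $\tau=\delta/(2k\,2^{k/2})$ ensures that
$\norm{T_\tau f-f}*\le\delta/2$. Choose $q\ge k$ of order
$\log N\,(\log\log N)^2$ such that $\varepsilon r\le\delta/2$.

By Theorem~\ref{thm:squares}, $T_\tau A=|\Phi|^2+D$, where $\Phi$ has degree at
most $q$ and $\norm D2\le\delta/2$. Hence $\alpha-f=\sigma+h$, with
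\begin{align*}
 \sigma(z)&\defeq\E_x\fro{\Phi(xz)B(x)^{1/2}}^2,\\
 h&\defeq T_\tau f-f+\sum_U\tr\big[\hat D(U)\hat B(U)\big]\chi_U.
\end{align*}
The function $\sigma$ is a sum of squares of polynomials of degree at most $q$.
So $h=\alpha-f-\sigma$ has degree at most $2q$. By the Cauchy--Schwarz
inequality, $\norm h*\le\delta$. Therefore $\delta+h$ is a non-negative
combination of $1$ and the squares $1\pm\chi_U=\frac12(1\pm\chi_U)^2$ with
$|U|\le2q$.
\end{IEEEproof}

We use the following theorem of Grigoriev~\cite{Grig} and
Schoenebeck~\cite{Scho}. Let $\alpha_0=1/2$ for Max-3XOR and $\alpha_0=7/8$ for
Max-3SAT. For each $\delta>0$ there is $\gamma>0$ such that, for all large $n$,
some instance $f$ with $O(n)$ constraints has two properties. First,
$\max f\le\alpha_0+\delta$. Second, for no $\alpha<1$ is $\alpha-f$ a sum of
squares of polynomials of degree at most $\gamma n$ on $\cube$.

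\begin{corollary}
\label{cor:csp}
Each of the following has size $\exp(\Omega(n/\log^2n))$.
\begin{enumerate}
\item Any SDP relaxation of Max-3XOR or Max-3SAT on $n$ variables that, for some
fixed $\delta>0$, has value at most $1-\delta$ on all instances with optimum at
most $\alpha_0+\delta$.
\item Any SDP description of the cut polytope of the complete graph on $n$
vertices.
\item Any SDP description of $\conv(\cC)\subseteq\R^n$, where the dual of $\cC$
belongs to a fixed asymptotically good family, such as the explicit codes of
Justesen~\cite{Jus}.
\end{enumerate}
\end{corollary}

\begin{IEEEproof}
For the first claim, apply Theorem~\ref{thm:csp} to the instance just quoted,
with $\alpha=1-\delta$ and error $\delta/2$. This gives
$\log N\,(\log\log N)^2=\Omega(n)$. The argument uses only the instances $f_y$
obtained from this one instance.

For the second claim, take the hard Max-3XOR instance for $\delta=1/4$, written
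in zero-one variables $\xi_i$. For each constraint, introduce a variable $\zeta$
for the product of its first two variables $\xi_i,\xi_j$. On zero-one points,
\[
 3\zeta+\xi_i\xi_j-2\xi_i\zeta-2\xi_j\zeta\ge0,
\]
with equality exactly when $\zeta=\xi_i\xi_j$. These equalities define a face of
the correlation polytope, i.e., of the convex hull of the rank-one matrices
$\xi\xi^{\mathsf T}$, on $O(n)$ zero-one variables. Every $f_y$ is an affine
function on this face. An SDP description of the correlation polytope thus gives
an exact relaxation of the same size for all $f_y$. The correlation polytope on
$m$ variables is affinely isomorphic to the cut polytope on $m+1$ vertices, and
the claim follows.

For the third claim, the rate of $\cC$ is bounded away from one. By counting,
there is a fixed $\delta>0$ such that at least half of all $y\in\cube$ are at
distance at least $\delta n/2$ from $\cC$. The dual distance is $\Omega(n)$, so
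Theorem~\ref{thm:bridge} applies with $\nu$ uniform on the cube.
\end{IEEEproof}

\section{Conclusions and Future Work}
\label{sec:conclusions}

Over the reals, a small convex program can decode a dense random code. Over
$\Ftwo$, a small LP or SDP relaxation can decode a code at constant noise only
if the code has linearly many short parity checks. This explains why the
guarantees in~\cite{DV} can be transferred in only one direction.

Three questions remain open. The first is whether the factor $\log^2q$ in
Theorem~\ref{thm:squares} can be removed. It comes from the factor $i^2$ in the
thresholds $k_i$, and removing it would improve our bounds to
$\exp(\Omega(n))$. The second is whether $p^{3/2}$ in Theorem~\ref{thm:bsc} can
be replaced by $p$, which matters when the number of errors is sublinear. The
third concerns codes that do have many short checks, for which our theorem gives
no obstruction. Such codes can approach capacity under LP decoding~\cite{FS},
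and it would be interesting to know how the size of the best relaxation must
grow as the gap to capacity shrinks.

\end{document}
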